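\documentclass[preprint,11pt]{elsarticle}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\QS}{QS}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LQ}{\mathcal Q}
\setlist[enumerate]{label=\textup{(\alph*)}}

\begin{document}
\begin{frontmatter}
\title{Quasisymmetry of Menger compacta}
\author{Claude}
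\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the cubical Menger compacta of dimension $k\ge2$ and base
$N\ge4$ whose conformal dimension is less than $k+1$. This condition
holds in every dimension and codimension once $N$ is at least the number
of $k$-faces of the cube. A quasisymmetry between connected open subsets
of two such compacta is the restriction of a grid similarity, and it
exists only if the compacta are equal. In particular, the universal
Menger space of each dimension $k\ge2$ has infinitely many pairwise
inequivalent self-similar models whose only quasisymmetries are the
symmetries of the cube. The proof rests on a distortion theorem for
quasi-self-similar, locally $(k-1)$-connected spaces with enough
$k$-cycles: below conformal dimension $k+1$, all local quasisymmetries
obey a common bound. The threshold in this theorem is sharp, and the
theorem also applies to boundaries of hyperbolic groups.
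\end{abstract}
\begin{keyword}
Menger compactum \sep quasisymmetric rigidity \sep conformal dimension
\sep persistent homology \sep self-similar set
\MSC[2020] 30L10, 28A80, 20F67
\end{keyword}
\end{frontmatter}

\section{Introduction}

A homeomorphism of a Sierpi\'nski carpet permutes its peripheral
circles. The rigidity theorems for square carpets begin with this fact.
The universal Menger compactum $\mu^k$ has no peripheral structure.
It is homogeneous \cite{Bes88}, so in its cubical model a homeomorphism
can carry a corner to any other point. Can a quasisymmetry nevertheless
recover the cube?

We show that it can, in every dimension $k\ge2$, when the conformal
dimension of the model is less than $k+1$. The homology classes of degree
$k$ take the place of the peripheral circles. No single class is
distinguished, but the number of independent classes on which a function
must oscillate is a topological invariant. This number bounds the
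distortion of every quasisymmetry. The reflections and translations of
the grid then determine the map.

Example~\ref{ex:spheres} shows that the distortion bound can fail when
the conformal dimension equals $k+1$.

\subsection{The class of compacta and the main theorems}

Throughout, $n,k,N$ are integers with
\begin{equation}\label{main:range}
 2\le k<n,\qquad N\ge4.
\end{equation}
Let $Q=[0,1]^n$. A digit in $\{0,\ldots,N-1\}$ is \emph{inner} if it is
neither $0$ nor $N-1$. Let $D$ be the set of
$d\in\{0,\ldots,N-1\}^n$ with at most $k$ inner entries. With
$\varphi_d(x)=(x+d)/N$, the \emph{Menger compactum} $M=M(n,k,N)$ is the
attractor
\[
 M=\bigcup_{d\in D}\varphi_d(M).
\]
At each step one keeps the subcubes that meet the $k$-skeleton. The set
$M$ has topological dimension $k$. For $n=k+1$ it is a Sierpi\'nski
space, and for $n\ge2k+1$ it is homeomorphic to $\mu^k$ by Bestvina's
characterization \cite{Bes88}.

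An embedding $f$ of one metric space in another is
\emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of
$[0,\infty)$, if
\[
 \frac{d(f(x),f(y))}{d(f(x),f(z))}
 \le\eta\!\left(\frac{d(x,y)}{d(x,z)}\right)
\]
whenever $x,y,z$ are distinct. The group of quasisymmetric
homeomorphisms of $X$ is $\QS(X)$. A \emph{local quasisymmetry} from $X$
to $X'$ is a homeomorphism from an open subset of $X$ onto an open
subset of $X'$ that is quasisymmetric near each point. We write
$\LQ(X)$ for the set of local quasisymmetries from $X$ to itself.

The \emph{conformal dimension} $\Cdim X$ is the infimum of the Assouad
dimensions of the quasisymmetric images of $X$. Our hypothesis is
\begin{equation}\tag{T}\label{main:T}
 \Cdim M(n,k,N)<k+1.
\end{equation}
It holds when $|D|<N^{k+1}$, and in particular when
$N\ge2^{n-k}\binom nk$ (Section~\ref{ex:section}).

\begin{theorem}\label{main:rigidity}
Let $M=M(n,k,N)$ and $M'=M(n',k',N')$ both satisfy \eqref{main:range}
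and \eqref{main:T}. Let $f$ be a local quasisymmetry from $M$ to $M'$
with nonempty connected domain. Then $(n,k,N)=(n',k',N')$ and
\begin{equation}\label{main:form}
 f(x)=N^jAx+b,
\end{equation}
where $j\in\Z$, $A$ is a signed permutation matrix, and
$b\in\Z[1/N]^n$.
\end{theorem}

\begin{corollary}\label{main:group}
If $M$ satisfies \eqref{main:range} and \eqref{main:T}, then
\[
 \QS(M)=\{R|_M:R\in\Iso(Q)\},
\]
a group of order $2^nn!$. Moreover, $M$ is not quasisymmetric to the
boundary of a hyperbolic group.
\end{corollary}

\begin{proof}
The symmetries of $Q$ preserve $M$. Conversely, a similarity of $M$ onto
itself preserves the convex hull $Q$. A hyperbolic group with infinite
boundary induces infinitely many quasisymmetries of that boundary.
\end{proof}

The first step of the proof does not use the grid. A \emph{$k$-circuit}
in a space $X$ is an embedded finite polyhedron that is the support of a
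nonzero rational $k$-cycle, and has no proper subcomplex supporting such
a cycle. An embedded $k$-sphere is an example.

\begin{definition}\label{main:admissible}
Let $k\ge2$. A compact connected metric space $X$ with more than one
point is \emph{$k$-admissible} if the following conditions hold.
\begin{enumerate}
\item $X$ is quasi-self-similar: there are $\eta_0$ and $r_0>0$ such that
each ball $B(x,r)$ with $r\le r_0$ has an $\eta_0$-quasisymmetric
embedding $\chi$ in $X$ whose image contains $B(\chi(x),r_0)$.
\item $X$ is locally $(k-1)$-connected.
\item If $O_1,O_2$ are nonempty open subsets of a connected open set
$U\subset X$, then some $k$-circuit in $U$ meets both.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main:distortion}
Let $X$ be $k$-admissible with $\Cdim X<k+1$. For each $\delta>0$ there
are $\lambda\ge1$ and $\eta$ with the following property. If
$f\in\LQ(X)$ is defined on $B(x,\lambda r)$ and
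\[
 \diam\bigl(X\setminus f(B(x,\lambda r))\bigr)\ge\delta,
\]
then $f$ is $\eta$-quasisymmetric on $B(x,r)$.
\end{theorem}

The point is that $\eta$ does not depend on $f$. The conformal dimension
need not be attained. Corollary~\ref{ex:groups} applies the theorem to
hyperbolic groups.

\subsection{Related work}

Bonk and Merenkov \cite{BM13,BM20} showed that the quasisymmetries of
the standard square carpets are isometries. Zeng and Su \cite{ZS15}
treated carpets with four holes. Wang and Wen \cite{WW26} classified the
planar grid carpets with a full frame and disjoint Jordan holes. Bonk,
Kleiner and Merenkov \cite{BKM09} proved M\"obius rigidity of Schottky
sets of measure zero in all dimensions, and Bonk, Lyubich and Merenkov
\cite{BLM16} treated postcritically finite carpet Julia sets. All these
arguments use peripheral circles or spheres.

Among Menger curves, Bourdon and Pajot \cite{BP00} and Xie \cite{Xie06}
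proved rigidity for boundaries of Fuchsian buildings. Hakobyan
\cite{Hak17} constructed quasisymmetrically co-Hopfian slit Menger
curves, and uncountably many inequivalent ones. Dymara and Osajda
\cite{DO07} realized $\mu^2$ and $\mu^3$ as boundaries of hyperbolic
groups. We know of no earlier determination of the quasisymmetry group
of a cubical Menger compactum of codimension at least two.

Theorem~\ref{main:distortion} compares a sum of oscillations with a
count of homology classes. Bourdon \cite{Bou07} characterized
quasi-M\"obius maps by their action on Besov spaces, whose norms are sums
of this kind. The upper bound for the count is a form of the estimate of
Cohen-Steiner, Edelsbrunner, Harer and Mileyko \cite{CEHM10} for the
total persistence of a Lipschitz function; see \cite{BPPPSS22} for
Sobolev functions. Our main estimate goes in the opposite direction.
The count plays the part that carpet modulus plays in \cite{BM13}.

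Three steps in the proof of Theorem~\ref{main:rigidity} are adapted from
Wang and Wen \cite[Lemmas~4.1 and~5.1, Proposition~7.1]{WW26}: the
continuation of an identity along a chain of cells, the normalization on
selected cells, and the use of small translations with ratios in a
discrete group. In the plane these steps rely on Merenkov's uniqueness
and stabilization theorems for Schottky maps \cite{Mer14}. We prove
substitutes in Sections~\ref{it:section} and~\ref{mi:section}. They
combine an iteration argument of the kind used for small subgroups
\cite{MZ55} with the chamber argument for reflection groups
\cite{Dav08}.

\subsection{The mechanism of the proof}

Let $u$ be a Lipschitz function on the target and put $w=u\circ f$.
Since the dimension is less than $k+1$, the values of $w$ on a typical
fibre of a Lipschitz map to $\R^k$ leave gaps. A circuit that meets the
fibre on both sides of a gap gives a homology class that cannot be split
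at the gap. The number of such classes is bounded in the target, where
$f$ plays no role. This yields
\[
 \sum_B(\osc_Bw)^{k+1}\le C
\]
for a family of balls of all sizes, with $C$ independent of $f$.
Theorem~\ref{main:distortion} follows.

Uniform distortion keeps the iterates of a map near the identity
equicontinuous. Two reflections whose product has this property must
share their mirror. For $k\ge2$ the mirrors of $M$ are connected and
dense. Hence a map near the identity is the identity on an open set, and
agreement with a grid homothety spreads through a connected domain.
These two facts conjugate small translations along a row of cells to
translations. The map is therefore affine on all edges, and then on a
cell.

Section~2 describes the compacta. Sections~3 and~4 prove
Theorem~\ref{main:distortion}, and Sections~5--8 prove
Theorem~\ref{main:rigidity}. Section~\ref{ex:section} contains examples
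and the application to groups.

Homology is singular with rational coefficients. Balls are open, and
$\Lambda B(x,r)=B(x,\Lambda r)$. The letters $C,c$ denote positive
constants that may change from line to line.

\section{Geometry and connectivity}

Condition \eqref{main:T} is not needed in this section. If $\varphi$ is a
composition of $m$ maps $\varphi_d$ with $d\in D$, we call $\varphi(Q)$
a \emph{retained cube} and $P=\varphi(M)$ a \emph{cell} of level $m$.
Put $M^\circ=M\cap(0,1)^n$ and $P^\circ=\varphi(M^\circ)$. Let $M_m$ be
the union of the retained cubes of level $m$. Two cells of one level are
\emph{adjacent} if their cubes share an $(n-1)$-face. A \emph{grid point}
is a point of $\Z[1/N]^n$.

For $t\in[0,1]$, let
\[
 I(t)=\bigl\{l\ge1:\ 1/N<\{N^{l-1}t\}<1-1/N\bigr\},
\]
where the inner braces denote the fractional part. We say that $t$ is
\emph{inner at level $l$} if $l\in I(t)$. Note that $I(0)$, $I(1)$ and
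$I(1/N)$ are empty, and that $I(2N^{-j})=\{j\}$ for $j\ge1$.

A \emph{mirror value} of level $l$ is a number $c=aN^{-l}\in(0,1)$ with
$a$ congruent to one of $2,\ldots,N-2$ modulo $N$. The sets
$\{x\in M:x_i=c\}$ are the \emph{mirrors}.

\begin{lemma}[Cells and mirrors]\label{geo:cells}
A point $x\in Q$ lies in $M$ if and only if at each level at most $k$ of
its coordinates are inner. Moreover:
\begin{enumerate}
\item A retained cube meets $M$ exactly in its cell, and this cell
contains the $k$-skeleton of the cube. A grid cube is retained if and
only if its interior meets $M$.
\item Any two cells of level $m$ containing $x$ are joined by a chain of
adjacent cells containing $x$.
\item If $c$ is a mirror value of level $l$, the reflection in
$\{x_i=c\}$ preserves $\{x\in M:|x_i-c|<N^{-l}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a closed grid interval $J$ of level $m$, let $I(J)$ be the set of
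$l\le m$ for which its $l$th digit is inner. A cube $\prod J_i$ is
retained exactly when each $l$ lies in at most $k$ of the sets $I(J_i)$.
If $t\in J$, then $I(t)\cap[1,m]\subset I(J)$, with equality for interior
points. If $t$ is the common endpoint of $J$ and $J'$, their digit
strings have the form $(\ldots,d-1,N-1,\ldots,N-1)$ and
$(\ldots,d,0,\ldots,0)$. So $I(J)$ and $I(J')$ differ in at most one
element, and their intersection is $I(t)\cap[1,m]$. Every $t$ therefore
lies in an interval $J_m(t)$ of level $m$ with
\begin{equation}\label{geo:best}
 I(J_m(t))=I(t)\cap[1,m].
\end{equation}

If a retained cube $\prod J_i$ contains $x$, replacing one factor $J_i$
by $J_m(x_i)$ gives another retained cube. This proves (b). It also
shows that $x\in M_m$ exactly when $\prod J_m(x_i)$ is retained, which
gives the description of $M$. Part (a) follows from this description and
from the fact that
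\[
 x_*=(1/N,\ldots,1/N)\in M^\circ.
\]
For (c), observe that $I(c+t)=I(c-t)$ when $|t|<N^{-l}$.
\end{proof}

\begin{lemma}[Connected slices]\label{geo:slices}
The set $M^\circ$ is connected and dense in $M$. If
$c\in\Z[1/N]\cap[0,1]$, the grid points of the slice
$\{x\in M:x_i=c\}$ are dense in it, and any two of them are joined by a
polygonal arc in the slice.
\end{lemma}

\begin{proof}
Take a grid point of the slice and call the coordinates other than $x_i$
free. Each is inner at finitely many levels. Choose the largest level
$l$ at which a free coordinate is inner, and move that coordinate to the
left endpoint of its inner interval of level $l$. During this motion the
number of inner coordinates does not increase at any level up to $l$. At
higher levels only the moving coordinate and $x_i$ can be inner. Since
$k\ge2$, the motion stays in $M$. At its end the coordinate is inner only
at levels below $l$. After finitely many steps no free coordinate is
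inner at any level. We may then move them to $1/N$ one at a time. This
proves the last assertion.

Rounding a coordinate down to the grid of level $m$ does not enlarge its
set $I$, so the grid points are dense in the slice. The same motions with
all coordinates free join each grid point of $M^\circ$ to $x_*$ inside
$M^\circ$. These grid points are dense in $M$, since every cell contains
an image of $x_*$.
\end{proof}

We record three consequences. The \emph{star} $S_m(x)$ is the
intersection of $M$ with the interior of the union of all grid cubes of
level $m$ in $\R^n$ that contain $x$. By the two lemmas, stars are
connected, and they form a neighbourhood basis. If $x$ lies on a mirror
$\{x_i=c\}$ of level at most $m$, the two halves
\[
 S_m^\pm(x)=\{y\in S_m(x):\pm(y_i-c)>0\}
\]
are connected as well; in the proof of Lemma~\ref{geo:cells}(b), change
only the factors other than the $i$th. The reflection exchanges the
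halves, and the part of the mirror in the star lies in the closure of
each.

Next, any $x,y\in M$ lie in a connected set of diameter at most
$C|x-y|$, namely the union of two intersecting cells. Finally, if $x,y$
lie in a connected open set $U\subset M$, then for all large $m$ there is
a chain of adjacent cells of level $m$ in $U$ from $x$ to $y$. To find
it, cover a continuum in $U$ joining the points and use
Lemma~\ref{geo:cells}(b).

\begin{lemma}[Admissibility]\label{geo:admissible}
The compactum $M(n,k,N)$ is $k$-admissible and has topological
dimension $k$.
\end{lemma}

\begin{proof}
A retained cube and its retained neighbours can form only finitely many
configurations up to scale and translation. Each occurs at some bounded
level. So every small ball is similar to a ball of $M$ whose radius is
bounded below, and $M$ is quasi-self-similar.

Let $X_m\subset M$ be the $k$-skeleton of $M_m$. On each grid interval of
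level $m$, collapse the first and last subintervals of level $m+1$ to the
endpoints and stretch the rest linearly. Doing this in each coordinate
gives a map $\tau_m:M_{m+1}\to X_m$. The linear homotopy from the
identity to $\tau_m$ stays in $M_{m+1}$ and keeps each point in the cubes
of level $m$ that contain it. The fibres of $\tau_m$ are small and $M$
contains a $k$-cube, so $\dim M=k$.

Let $\gamma:S^j\to S_m(x)$ be continuous, with $j<k$. For $l\ge m$, the
maps $\tau_l\gamma$ and $\tau_{l+1}\gamma$ take values in $X_{l+1}$ and
are homotopic in $M_{l+1}$, with tracks of diameter at most $CN^{-l}$.
The cylinder $S^j\times[0,1]$ has dimension at most $k$. Cellular
approximation therefore pushes the homotopy into $X_{l+1}$, fixing its
ends and moving each point within a cube of level $l+1$. Concatenating
these homotopies joins $\tau_m\gamma$ to $\gamma$ in $B(x,CN^{-m})$. The
union of the retained cubes of level $m$ containing $x$ is star-shaped,
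so $\tau_m\gamma$ contracts in its $k$-skeleton. Thus $M$ is locally
$(k-1)$-connected.

Given $O_1,O_2\subset U$, take a chain of adjacent cells in $U$ that
starts inside $O_1$ and ends inside $O_2$. The boundaries of the
$k$-faces of their cubes form a finite family of rational chains. Its
minimal dependent subsets are $k$-circuits. By Whitney's theorem, the
relation of being equal or lying in a common minimal dependent set is
transitive \cite[Section~4.1]{Oxl11}. Two $k$-faces of a $(k+1)$-face are
related, hence so are all $k$-faces of one cube. Adjacent cubes share a
$k$-face. So one circuit contains a face in $O_1$ and a face in $O_2$.
\end{proof}

\section{Circuits and homology at every scale}

In this section and the next, $X$ is $k$-admissible and $\Cdim X<k+1$.
The hypotheses and the conclusion of Theorem~\ref{main:distortion}
survive a quasisymmetric change of metric, because in a connected space
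each ball of one metric lies between two comparable balls of the other.
We may therefore assume that $\diam X=1$ and that
\begin{equation}\label{sc:cover}
 \text{an $\varepsilon r$-separated subset of $B(x,r)$ has at most
 $C\varepsilon^{-s}$ points}
\end{equation}
for $0<\varepsilon\le1$, where $0<s<p$ and $p=k+1$.

\begin{lemma}[Scale-invariant connectivity]\label{sc:linear}
There are $\Lambda\ge4$ and $r_1>0$ such that the following hold for
$x\in X$ and $r\le r_1$.
\begin{enumerate}
\item For $0\le j<k$, every continuous map $S^j\to B(x,r)$ extends to a
map of the $(j+1)$-disc into $B(x,\Lambda r)$.
\item Two points outside $B(x,r)$ are joined by a path outside
$B(x,r/\Lambda)$.
\item Let $A_1,A_2\subset B(x,3r)$ be disjoint balls of radius
$\varepsilon r$. There are a $k$-circuit $Z\subset B(x,\Lambda r)$ with
$k$-simplices $\sigma_i\subset A_i$, and a $(K/r)$-Lipschitz map
$v:X\to\R^k$, where $K=K(\varepsilon)$, with these properties. Outside
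$B(x,\Lambda r)$ the map $v$ is a constant of norm at least $1$. On $Z$
we have $|v|\ge1$ off the interiors of $\sigma_1$ and $\sigma_2$. The
degree of $v|_{\partial\sigma_1}$ about $0$ is nonzero.
\end{enumerate}
Part \textup{(b)} and the case $j=0$ of \textup{(a)} hold for all $r>0$.
\end{lemma}

\begin{proof}
Call the embeddings in Definition~\ref{main:admissible} charts. When
$B(x,r)$ carries the metric $d/r$, the charts and their inverses have a
common modulus of continuity. Decrease $r_0$ so that
$B(\chi(x),r_0)\subset\chi(B(x,r/2))$ for every chart. By compactness
there is $r'<r_0/8$ such that, for every $a\in X$, the ball $B(a,4r')$
lies in a connected open subset of $B(a,r_0/2)$, and spheres of dimension
less than $k$ in $B(a,r')$ contract in $B(a,r_0)$. For large $\Lambda$, a
chart on $B(x,\Lambda r)$ maps $B(x,3r)$ into $B(\chi(x),r')$. This
proves (a).

A circuit has no cut point, since its cycle would split there. By
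Definition~\ref{main:admissible}(c), no point separates a connected open
set. It follows that for each $\delta>0$ there is $\delta'>0$ such that
two points of $B(a,r')\setminus B(a,\delta)$ are always joined by a path
in $B(a,r_0)\setminus B(a,\delta')$. Otherwise we pass to a limit of the
three points, join the two limit endpoints by a path avoiding the limit
centre, and contradict local path connectedness. In a chart this gives
fixed $0<\theta'<\theta<1$ such that two points at distance $\theta r$
from $x$ are joined outside $B(x,\theta'r)$. Diverting a path in this way
proves (b).

For (c), first let $Z$ be a circuit in an open set $U$, with cycle $z$
and distinct $k$-simplices $\sigma_1,\sigma_2$. Some integer cochain
$m_1\sigma_1^*+m_2\sigma_2^*$ with $m_1\ne0$ vanishes on $z$. Since $z$
spans $H_k(Z)$, a nonzero multiple of this cochain is the coboundary of
an integer cochain $b$. Send the $(k-2)$-skeleton to one point of the
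sphere of radius $2$ in $\R^k$, and map each $(k-1)$-simplex $\tau$ to
that sphere with degree $b(\tau)$. The resulting map has nonzero degree
on $\partial\sigma_1$. It has degree zero on the boundary of each
$k$-simplex other than $\sigma_1,\sigma_2$, so it extends over those
simplices. Tietze's theorem extends it to $v_0:X\to\R^k$, constant of
norm $2$ outside $U$.

Now take a chart $\chi$ on $B(x,\Lambda r)$. Each $\chi(A_i)$ contains a
ball of radius $\delta(\varepsilon)\le r'$. So it contains a ball $O_i$
of radius $\delta/2$ centred in a fixed finite $(\delta/2)$-net. For each
of the finitely many pairs $O_1,O_2$ that occur, fix a connected open set
$U$ containing both and lying within $r_0/2$ of the centre of $O_1$.
Fix also a circuit in $U$ with simplices $\sigma_i\subset O_i$, and a map
$v_0$. Pull these back by $\chi$. The map $v_0\chi$ is constant outside
$B(x,\Lambda r/2)$ and extends by that constant to $X$. Its modulus of
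continuity for $d/r$ depends only on $\varepsilon$. A Lipschitz partition
of unity at a small multiple of $r$ gives the required $v$, within
distance $1$ of $v_0\chi$.

The last assertion follows on increasing $\Lambda$.
\end{proof}

\begin{lemma}[Monotone test functions]\label{sc:test}
Let $r\le1$ and $z\in B(x,r)$, and suppose that $B(x,2\Lambda^2r)\ne X$.
There is a $(C/r)$-Lipschitz function $u:X\to[0,1]$ such that
$u(x)=u(z)=0$, $u=1$ outside $B(x,2\Lambda^2r)$, and the sets
$\{u\le t\}$ and $\{u\ge t\}$ are connected for $0\le t\le1$.
\end{lemma}

\begin{proof}
Let $E$ be a path from $x$ to $z$ in $B(x,\Lambda r)$. By
Lemma~\ref{sc:linear}(b), one component $F$ of
$X\setminus B(x,2\Lambda r)$ contains $X\setminus B(x,2\Lambda^2r)$. Take
a $(1/r)$-Lipschitz function $u_0:X\to[0,1]$ equal to $0$ on $E$ and to
$1$ on $F$. Let $F_t$ be the component of $\{u_0\ge t\}$ containing $F$,
and put $u_1(y)=\max\{t\in[0,1]:y\in F_t\}$. If a connected set $A$ meets
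$F_t$, it lies in $F_{t-\osc_Au_0}$. Thus $\osc_Au_1\le\osc_Au_0$.

Next let $E_t$ be the component of $\{u_1\le t\}$ containing $E$, and put
$u(y)=\min\{t\in[0,1]:y\in E_t\}$. Again oscillation on connected sets
does not increase, so Lemma~\ref{sc:linear}(a) gives the Lipschitz bound.
We have $u=0$ on $E$, $u=1$ on $F$, and $\{u\le t\}=E_t$. For $t<1$, the
set $\{u>t\}$ is the union of the connected set $\{u_1>t\}$ and some
components of $\{u_1\le t\}$. Each such component meets the closure of
$\{u_1>t\}$, because $X$ is a continuum. So $\{u>t\}$ is connected.
Finally, for $t>0$ the set $\{u\ge t\}$ is a decreasing intersection of
closures of such sets.
\end{proof}

For an interval $J=(a,b)$, define
\[
 \beta(u,J)=\dim\operatorname{coker}\bigl(
 H_k(\{u<b\})\oplus H_k(\{u>a\})\longrightarrow H_k(X)\bigr).
\]
This is the number of independent classes that cannot be split at $J$.

\begin{lemma}[Counting classes]\label{sc:count}
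Let $u$ be the function of Lemma~\ref{sc:test}, and let $\mathcal D_l$ be
the set of open dyadic intervals of length $2^{-l}$ in $[0,1]$. Then
\[
 \sum_{J\in\mathcal D_l}\beta(u,J)\le C2^{ls}.
\]
\end{lemma}

\begin{proof}
Put $\varrho=c2^{-l}r$ with $c$ small, and fix a maximal
$\varrho$-separated set in $X$. Let $t$ be the midpoint of $J$. Let $Y$
be the open $\varrho$-neighbourhood of $u^{-1}(t)$, and let
$\mathcal N_J$ be the set of net points within $2\varrho$ of $u^{-1}(t)$.
By the Mayer--Vietoris sequence, $\beta(u,J)$ is the rank of the
connecting map $H_k(X)\to H_{k-1}(u^{-1}(J))$. A smaller interval about
$t$ has its preimage in $Y$. By naturality, the connecting map factors
through $H_{k-1}(Y)$.

Let $\Delta$ be the simplicial complex whose simplices are the subsets of
$\mathcal N_J$ with at most $k$ points and diameter at most $3\varrho$.
Lemma~\ref{sc:linear}(a) gives a map $\pi:\Delta\to X$ that fixes the
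vertices and sends simplices to sets of diameter at most $C\varrho$. A
class in $H_{k-1}(Y)$ is carried by a map $\gamma$ from a finite complex
of dimension $k-1$. Subdivide until the images of simplices have diameter
less than $\varrho$, and send each vertex to a net point within $\varrho$
of its image. This defines a simplicial map $\gamma'$ into $\Delta$.
Filling prisms of dimension at most $k$ by Lemma~\ref{sc:linear}(a) gives
a homotopy from $\gamma$ to $\pi\gamma'$ within distance $C\varrho$ of
$u^{-1}(t)$. For small $c$, all of this takes place in $u^{-1}(J)$. Hence
\[
 \beta(u,J)\le\dim H_{k-1}(\Delta)\le C|\mathcal N_J|.
\]
The sets $\mathcal N_J$ are disjoint and lie in $B(x,3\Lambda^2r)$. Now
apply \eqref{sc:cover}.
\end{proof}

\section{Uniform distortion}

\begin{proposition}[Inner and outer radii]\label{un:radii}
There is $H\ge1$, depending only on $X$, with the following property. Let
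$f\in\LQ(X)$ be defined on a neighbourhood of the closed ball
$\overline B(x,R)$. Put $Y=X\setminus f(B(x,R))$, and suppose that
$\diam Y\ge\delta>0$. Then
\[
 d(f(x),f(y))\le H\delta^{-1}\dist(f(x),Y)
 \qquad\text{for }y\in B(x,R/H).
\]
\end{proposition}

\begin{proof}
Since $Y\ne\varnothing$, we have $R\le1$. Put $r=2\dist(f(x),Y)$ and take
$H\ge8\Lambda^2$. There is nothing to prove if $4\Lambda^2r\ge\delta$, or
if $f(y)\in B(f(x),2\Lambda^2r)$. In the remaining case both $f(y)$ and
some point of $Y$ lie outside this ball. Apply Lemma~\ref{sc:test} at
$f(x)$, with $z$ a nearest point of $Y$. The function $u$ takes both
values $0$ and $1$ on $Y$. Put $w=u\circ f$, so that $w(x)=0$ and
$w(y)=1$.

Let $\mathcal B_m$ consist of the balls of radius $2^{-m}$ centred in a
maximal $2^{-m-1}$-separated set. Let $\mathcal F$ be the family of all
such balls $B(a,\varrho)$ with $\varrho\le r_1$ and
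$d(a,x)+4\Lambda\varrho\le R$. Write $o(B)=\osc_Bw$. We shall prove
\begin{equation}\label{un:sum}
 \sum_{B\in\mathcal F}o(B)^p\le C,
\end{equation}
with $C$ depending only on $X$. This suffices. For every dyadic radius
between $2d(x,y)$ and $cR$, some ball of $\mathcal F$ contains $x$ and
$y$ and contributes $1$ to the sum. So \eqref{un:sum} bounds $R/d(x,y)$,
and the remaining case cannot occur when $H$ is large.

\emph{Finiteness.} In this paragraph only, constants may depend on $f$.
Quasisymmetric maps of connected sets are locally H\"older continuous
\cite[Chapter~11]{Hei01}. Thus $\diam f(B)\le C\theta^m$ for
$B\in\mathcal F\cap\mathcal B_m$, where $\theta<1$. By local
quasisymmetry and compactness, the images of the centres of distinct
$B,B'\in\mathcal F\cap\mathcal B_m$ are at distance at least
$c\diam f(B)$. By \eqref{sc:cover}, at most $C2^{ls}$ of these balls have
$\diam f(B)\ge2^{-l}$. Hence
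\[
 \sum_{B\in\mathcal F\cap\mathcal B_m}(\diam f(B))^p\le C\theta^{m(p-s)}.
\]
Since $u$ is Lipschitz, the sum in \eqref{un:sum} is finite.

\emph{A gap in a fibre.} For $B\in\mathcal F\cap\mathcal B_m$ and
$j\ge1$, put
\[
 \mathcal B_j(B)=\{A\in\mathcal B_{m+j}:A\cap\Lambda B\ne\varnothing\},
 \qquad
 S_j(B)=\Bigl(\sum_{A\in\mathcal B_j(B)}o(A)^p\Bigr)^{1/p}.
\]
The family $\mathcal B_j(B)$ lies in $\mathcal F$ and has at most
$C2^{js}$ members. Each $A$ belongs to $\mathcal B_j(B)$ for a bounded
number of balls $B$. Therefore, with norms in $\ell^p(\mathcal F)$,
\begin{equation}\label{un:overlap}
 \|S_j\|\le C_0\|o\|,
\end{equation}
where $C_0$ does not depend on $j$.

Fix integers $i,j\ge2$, to be chosen below. Take $y_1,y_2\in B$ with
$w(y_2)-w(y_1)\ge o(B)/2$. The continuum $\{u\le w(y_1)\}$ contains
$f(y_1)$ and meets $Y$. It therefore contains a subcontinuum in
$f(\overline{2B})$ that joins $f(y_1)$ to the boundary of $f(2B)$. The
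preimage has diameter at least $2^{-m}$, so it meets at least $2^{i-1}$
balls of $\mathcal B_i(B)$. One of them, $A_1\subset3B$, has
$o(A_1)\le2^{(1-i)/p}S_i(B)$. In the same way we find $A_2$ meeting
$\{w\ge w(y_2)\}$. The interval
$I=(\sup_{A_1}w,\inf_{A_2}w)$, which may be empty, satisfies
\begin{equation}\label{un:I}
 o(B)\le2|I|+8\cdot2^{-i/p}S_i(B).
\end{equation}

Suppose that $I$ is nonempty. Then $A_1$ and $A_2$ are disjoint.
Lemma~\ref{sc:linear}(c) supplies a circuit $Z_B\subset\Lambda B$ with
cycle $z_B$, and a map $v$, with $K=K(2^{-i})$. For
$A\in\mathcal B_j(B)$, the set $v(A)$ lies in a ball of radius $K2^{-j}$.
Average over the open unit ball of $\R^k$ and use H\"older's inequality.
Since $1-1/p=k/p$, we obtain a point $\xi$ in that ball with
\begin{equation}\label{un:fibre}
 \sum_{\substack{A\in\mathcal B_j(B)\\ \xi\in v(A)}}o(A)
 \le K^k2^{-jk}\sum_{A\in\mathcal B_j(B)}o(A)
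 \le CK^k2^{-jk(1-s/p)}S_j(B).
\end{equation}
For each $A$ on the left, remove from $I$ the closed convex hull of
$w(A)$. At most $C2^{js}$ open intervals remain. Let $J_B$ be a longest
one and $t(B)$ its length. Put $t(B)=0$ if nothing remains or if $I$ is
empty. By \eqref{un:I} and \eqref{un:fibre},
\[
 o(B)\le C2^{js}t(B)+8\cdot2^{-i/p}S_i(B)+CK^k2^{-jk(1-s/p)}S_j(B).
\]
Choose first $i$ and then $j$ so that the last two coefficients are less
than $1/(4C_0)$. This is possible because $s<p$, and the choices depend
only on $X$. Since $\|o\|$ is finite, \eqref{un:overlap} gives
\begin{equation}\label{un:absorb}
 \|o\|\le C\|t\|.
\end{equation}

\emph{Independent classes.} Suppose that $t(B)>0$. Extend $v\circ f^{-1}$
by its constant value to a continuous map $V:X\to\R^k$. The fibre
$v^{-1}(\xi)$ lies in $\Lambda B$ and is covered by the balls on the left
of \eqref{un:fibre}. Hence $(u,V):X\to\R^{k+1}$ omits the segment
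$J_B\times\{\xi\}$. Fix a point $q$ of this segment. The winding number
about $q$ is a linear functional
\[
 \alpha_B:H_k(X)\longrightarrow H_k(\R^{k+1}\setminus\{q\})=\mathbb Q.
\]
It vanishes on the classes carried by any set whose image misses one of
the two rays from $q$ in $\R\times\{\xi\}$. If $(a,b)\subset J_B$, this
applies to $\{u<b\}$ and to $\{u>a\}$. So $\alpha_B$ descends to the
cokernel that defines $\beta(u,J)$, for each $J\subset J_B$.

On $Z_B$, the fibre lies in the interiors of $\sigma_1$ and $\sigma_2$.
The values of $w$ are below $J_B$ on $\sigma_1$ and above it on
$\sigma_2$. Counting intersections with the lower ray shows that
$\alpha_B(f_*z_B)$ is, up to sign, the coefficient of $\sigma_1$ in $z_B$
times the degree of $v|_{\partial\sigma_1}$. Thus
\[
 \alpha_B(f_*z_B)\ne0.
\]
On the other hand, $\alpha_B(f_*z_{B'})=0$ in two cases. If
$\Lambda B'\cap\Lambda B=\varnothing$, then $Z_{B'}$ misses the fibre. If
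$B'$ has radius at most $2^{-m-j}/(4\Lambda)$, then $Z_{B'}$ lies in one
ball $A\in\mathcal B_{m+j}$. Either $A$ misses the fibre, or $w(A)$ lies
on one side of $J_B$. In both cases one ray is missed.

Divide $\mathcal F$ into a bounded number of subfamilies, so that two
balls in one subfamily either have equal radii and disjoint
$\Lambda$-dilates, or have radii in a ratio at least $4\Lambda2^j$.
Within a subfamily the matrix $\alpha_B(f_*z_{B'})$ is triangular with
nonzero diagonal. Its functionals are therefore independent. If
$t(B)>2^{1-l}$, then $J_B$ contains an interval of $\mathcal D_l$.
Lemma~\ref{sc:count} now gives
\[
 \#\{B\in\mathcal F:t(B)>2^{1-l}\}\le C2^{ls}.
\]
Since $t\le1$ and $s<p$, we conclude that $\|t\|\le C$. Together with
\eqref{un:absorb}, this proves \eqref{un:sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:distortion}]
Let $U$ be the component of $B(x,\Lambda r)$ containing $B(x,r)$. Take
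distinct $a,b,e\in U$ with $d(a,b)\le d(a,e)$, and put $R=d(a,e)/2$. By
Lemma~\ref{sc:linear}(a) and \eqref{sc:cover}, there is a chain
$a=a_0,\ldots,a_q=b$ in $B(a,CR)$ with steps shorter than $R/H$ and with
$q$ bounded. If $\lambda$ is large, Proposition~\ref{un:radii} applies to
each ball $B(a_i,R)$. One of $a,e$ lies outside that ball, so
\[
 d(f(a_{i+1}),f(a_i))
 \le H\delta^{-1}\bigl(d(f(a_i),f(a))+d(f(a),f(e))\bigr).
\]
By induction, $d(f(a),f(b))\le C(\delta)\,d(f(a),f(e))$. Thus $f|_U$ is
weakly quasisymmetric. A weakly quasisymmetric embedding of a connected
doubling space in a doubling space is quasisymmetric, with a control
function depending only on the constants \cite[Theorem~10.19]{Hei01}.
\end{proof}

\section{Iteration of small maps}\label{it:section}

From now on $M$ satisfies \eqref{main:T}. Call $g\in\LQ(M)$ \emph{small}
if its domain and image have diameter less than $1$. The image then
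contains at most one vertex of $Q$. Theorem~\ref{main:distortion} and
Lemma~\ref{geo:admissible} give $\lambda$ and $\eta$ such that
\begin{equation}\label{it:U}
 \text{a small map defined on $B(x,\lambda r)$ is $\eta$-quasisymmetric
 on $B(x,r)$.}
\end{equation}
Compositions are taken on their natural domains. Restrictions, inverses
and compositions of small maps are small. In this section all constants
depend only on $M$.

\begin{lemma}[Cycles cannot slide]\label{it:pin}
There is $\kappa\ge1$ such that the following holds. Let $g$ be small,
let $g^0,\ldots,g^l$ be defined on $B(x,\kappa\delta)$, and suppose that
$|g^{j+1}-g^j|\le\delta$ there for $j<l$. Then
$|g^l(x)-x|\le\kappa\delta$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Take a retained cube of side
$\ell=N^{-m}$. Let $\Sigma\subset M$ be the boundary of one of its
$(k+1)$-faces, and let $\sigma$ be a $k$-face of $\Sigma$, say parallel
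to $e_1,\ldots,e_k$. Let $J_1,\ldots,J_k$ be the parts of its sides that
are inner at level $m+1$. If $y\in M$ and $y_i\in J_i$ for $i\le k$, each
other coordinate of $y$ is within $\ell/N$ of $\ell\Z$. Let $O$ be the
set of these $y$ whose other coordinates are within $\ell/N$ of those of
$\sigma$. The remaining such points are at distance at least $\ell/2$
from $O$. Project $O$ to $\prod J_i$, collapse the boundary of this box
to a point, and send $M\setminus O$ to that point. This gives a
$(C/\ell)$-Lipschitz map $\pi:M\to S^k$ of degree $\pm1$ on $\Sigma$.

If $\ell\ge C\delta$ and $\Sigma\subset B(x,\kappa\delta)$, the maps
$\pi g^j|_\Sigma$ are all homotopic. Hence $g^l(\Sigma)$ meets $O$. Apply
this to two opposite corner subcubes of a retained cube that contains $x$
and has side a large bounded multiple of $\delta$. We obtain points
$y_1,y_2$ with $|y_1-y_2|\ge\delta$ such that $y_i$ and $g^l(y_i)$ lie in
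$B(x,C\delta)$. Now \eqref{it:U} bounds $|g^l(x)-g^l(y_1)|$ by a multiple
of $\delta$.
\end{proof}

\begin{lemma}[Recurrence]\label{it:recur}
For $C_1\ge1$ and $\varepsilon>0$ there is $J_0$ with the following
property. Let $g$ be small. Suppose that $g^0,\ldots,g^{J_0}$ are defined
on $B(x,\lambda C_1r)$, and that each maps $B(x,r)$ onto a subset of
$B(x,C_1r)$ of diameter at least $r/C_1$. Then
$|g^d-\id|\le\varepsilon r$ on $B(x,r)$ for some $1\le d\le J_0$.
\end{lemma}

\begin{proof}
The maps are $\eta$-quasisymmetric on $B(x,C_1r)$. After rescaling by
$1/r$, they are bounded and equicontinuous on $B(x,r)$. Given
$\varepsilon'>0$, for large $J_0$ two of them, $g^a$ and $g^{a+d}$,
differ there by at most $\varepsilon'r$. If $y\in B(x,r)$ and
$|g^d(y)-y|>\varepsilon r$, then
\[
 r/C_1\le\diam g^a(B(x,r))
 \le2\eta(2C_1/\varepsilon)\,|g^a(g^d(y))-g^a(y)|.
\]
This is impossible for small $\varepsilon'$.
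\end{proof}

For a small map $g$, let $\Omega(g)$ be the interior of the set on which
all $g^j$, $j\in\Z$, are defined. By \eqref{it:U}, \emph{the iterates of
$g$ are equicontinuous at each point of $\Omega(g)$.}

\begin{proposition}[Stability]\label{it:stable}
There is $\Theta\ge1$ such that every small map $g$ has the following
properties.
\begin{enumerate}
\item If $g$ is defined on $B(x,r)$ and $|g-\id|\le\delta$ there, then
$B(x,r-\Theta\delta)\subset\Omega(g)$, and $|g^j-\id|\le\Theta\delta$ on
this ball for all $j\in\Z$.
\item If $g$ fixes each point of a nondegenerate continuum containing
$z$, then $z\in\Omega(g)$.
\item Let $z\in\Omega(g)$ be a fixed point in the interior of a segment
$\gamma\subset M$. If $g$ maps a neighbourhood of $z$ in $\gamma$ into
$\gamma$ and preserves order, then $g=\id$ on $\gamma$ near $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), we first find constants $J\ge2$ and $C_2$ such that
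\begin{equation}\label{it:half}
 |g^J(x)-x|\le\delta/2\qquad\text{if }r\ge C_2\delta.
\end{equation}
Take $J_0\ge2$ from Lemma~\ref{it:recur} for $C_1=4$ and
$\varepsilon=1/(16\kappa^2)$, and put $J=J_0!$. For $0\le j\le J$ the map
$g^j$ is defined on $B(x,r-J\delta)$. By Lemma~\ref{it:pin}, it moves the
points of $B(x,r-(J+\kappa)\delta)$ by at most $\kappa\delta$. For large
$C_2$, Lemma~\ref{it:recur} therefore applies to $B(x,8\kappa\delta)$.
It gives $d\le J_0$ such that $|g^d-\id|\le\delta/(2\kappa)$ on this
ball. The first $J$ iterates of $g$ keep $B(x,\delta/2)$ inside the same
ball. Since $d$ divides $J$, Lemma~\ref{it:pin} applied to $g^d$ proves
\eqref{it:half}.

Apply \eqref{it:half} at all centres, and repeat with $g^J$ in place of
$g$. For every $m$, the map $g^{J^m}$ is defined on $B(x,r-2C_2\delta)$
and moves its points by at most $2^{-m}\delta$. Write a positive integer
in base $J$. The corresponding iterate is defined on
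$B(x,r-2(C_2+J)\delta)$ and moves points by at most $2J\delta$.

The same argument applies to $g^{-1}$, because
\begin{equation}\label{it:onto}
 g(B(x,r))\supset B(x,r-C\delta).
\end{equation}
Indeed, a point $y$ of the second ball is joined to $g(y)$ by a connected
set of diameter at most $C'\delta$. This set misses the boundary of the
open set $g(B(y,(C'+2)\delta))$, so it lies inside it.

For (b), take $r$ so small that the required finite number of iterates
are defined on a large multiple of $B(z,r)$. They fix $z$ and a point at
distance $r/2$ from $z$. By \eqref{it:U}, Lemma~\ref{it:recur} applies
with $C_1=2+\eta(2)$ and $\varepsilon=1/(2\Theta)$. Part (a) gives
$z\in\Omega(g^d)=\Omega(g)$.

For (c), equicontinuity at $z$ keeps the orbit of a nearby point
$y\in\gamma$ in a small subsegment of $\gamma$. The orbit is monotone, so
$g^j(y)$ tends to a fixed point $y_\infty\in\Omega(g)$. Equicontinuity at
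$y_\infty$ gives $y=g^{-j}(g^j(y))\to y_\infty$. Thus $y$ is fixed.
\end{proof}

\section{Mirrors and local propagation}\label{mi:section}

Let $W=\{x\in M:x_i=c\}$ and $W'=\{x\in M:x_i=c'\}$ be mirrors, and let
$\Phi\in\LQ(M)$. Restrict their reflections $\rho,\rho'$ to invariant
open subsets of $M$, the second contained in the image of $\Phi$. Put
\[
 \sigma=\Phi^{-1}\rho'\Phi,\qquad g=\rho\sigma.
\]
We always choose the subsets so that $g$ is small. The involutions $\rho$
and $\sigma=\rho g$ preserve $\Omega=\Omega(g)$. Let $\Xi$ be the closure
in $\Omega$ of the union of the fixed sets of the involutions $\rho g^j$,
$j\in\Z$. This set is invariant under $\rho$ and $\sigma$.

\begin{lemma}[Two reflections]\label{mi:two}
Let $z\in W$, and let $S=S_m(z)\subset\Omega$ be a star with $m$ at least
the level of $c$. Suppose that a component $\Omega_0$ of
$\Omega\setminus\Xi$ meets $S^+$ and satisfies $g(\Omega_0)=\Omega_0$.
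Then
\begin{equation}\label{mi:match}
 x\in W\quad\Longleftrightarrow\quad\Phi(x)\in W'
\end{equation}
for all $x\in S$.
\end{lemma}

\begin{proof}
Each $\rho g^j$ maps $\Omega_0$ onto $\Omega_1=\rho(\Omega_0)$. The
functions $x_i-c$ and $\Phi_i-c'$ vanish only on $\Xi$, and are odd under
$\rho$ and $\sigma$, respectively. So each has one sign on $\Omega_0$ and
the opposite sign on $\Omega_1$.

Let $x$ be a boundary point of $\Omega_0$ in $\Omega$. It lies in $\Xi$,
so it is a limit of fixed points of maps $\tau_l=\rho g^{j_l}$. By
equicontinuity, $\tau_l(x)\to x$. Again by equicontinuity, $\tau_l$ sends
points of $\Omega_0$ near $x$ to points of $\Omega_1$ near $x$. Hence
$x\in\overline{\Omega_1}$, and both functions vanish at $x$.

The connected set $S^+$ thus misses the boundary of $\Omega_0$. It
follows that $S^+\subset\Omega_0$ and $S^-\subset\Omega_1$, and that
$S\cap W$ lies in that boundary. This proves \eqref{mi:match}.
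\end{proof}

A \emph{grid homothety} is a map $L(x)=N^jx+b$ with $j\in\Z$ and
$b\in\Z[1/N]^n$.

\begin{lemma}[From a segment to a coordinate]\label{mi:slice}
Let $\Phi\in\LQ(M)$ be defined on a neighbourhood of a cell $P$, and let
$L$ be a grid homothety. Let $\gamma\subset P$ be a segment parallel to
$e_i$ whose endpoints are grid points on opposite faces of the cube. If
$\Phi=L$ on $\gamma$, then the coordinates $\Phi_i$ and $L_i$ agree on
$P$.
\end{lemma}

\begin{proof}
Let $W=\{x\in M:x_i=c\}$ be a mirror of high level that crosses $\gamma$
at an interior point $z$. Then $c'=L_i(z)$ is also a mirror value. Form
$g$ near $z$. On $\gamma$ we have $\sigma=\rho$ near $z$, so $g$ fixes a
subsegment about $z$. By Proposition~\ref{it:stable}(b), $\Omega$
contains a star $S$ at $z$. Take a point $y\in S^+$ of that subsegment.
Every $\rho g^j$ sends $y$ to $\rho(y)\ne y$, so equicontinuity gives
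$y\notin\Xi$. The component containing $y$ is invariant under $g$. By
Lemma~\ref{mi:two}, \eqref{mi:match} holds near $z$.

We continue along a polygonal arc in $W\cap P$ starting at $z$. Suppose
that $z_1$ is the first point of the arc with no neighbourhood on which
\eqref{mi:match} holds. By continuity, $\Phi(z_1)\in W'$, so we may form
$g$ near $z_1$. It fixes a subarc ending at $z_1$. Hence $\Omega$
contains a star $S$ at $z_1$. Choose an earlier point $y\in S$ of the
arc. Near $y$, both $\rho$ and $\sigma$ have fixed set $W$.

We claim that $\Xi$ coincides with $W$ near $y$. We have
$\rho g^{2l}=g^{-l}\rho g^l$ and $\rho g^{2l+1}=g^{-l}\sigma g^l$. If $x$
is fixed by one of these maps, then $g^l(x)$ is fixed by $\rho$ or by
$\sigma$. If $x$ is close to $y$, then so is $g^l(x)$, uniformly in $l$.
Thus $g^l(x)$ lies in $W$ and is fixed by $g$, and $x=g^l(x)\in W$. This
proves the claim.

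Take a small star at $y$. The function $\Phi_i-c'$ has constant sign on
each of its halves, and $\sigma$ reverses that sign. So $\sigma$, like
$\rho$, exchanges the two sides of $W$ near $y$. The component of
$\Omega\setminus\Xi$ containing the positive half is therefore invariant
under $g$, and it meets $S^+$. Lemma~\ref{mi:two} contradicts the choice
of $z_1$.

By Lemma~\ref{geo:slices} and continuity, $\Phi_i=c'=L_i$ on all of
$W\cap P$. These mirrors meet every subcell of $P$, so their union is
dense in $P$.
\end{proof}

\begin{proposition}[Propagation]\label{mi:propagation}
Let $\Phi\in\LQ(M)$ have connected domain $V$. If $\Phi$ agrees with a
grid homothety $L$ on a nonempty open set, then $\Phi=L$ on $V$.
\end{proposition}

\begin{proof}
Every point of $V$ is reached from the given open set by a chain of
adjacent cells in $V$. Choose their level so high that $\Phi=L$ on the
first cell and $L$ maps their cubes to grid cubes. It is enough to pass
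from a cell $P$ on which $\Phi=L$ to an adjacent cell $P'$. Suppose that
their common face is normal to $e_1$. Lemma~\ref{mi:slice}, applied to
the edges of this face, gives $\Phi_i=L_i$ on $P'$ for $i\ge2$.

Let $\gamma\subset M$ be the segment across $P\cup P'$ parallel to $e_1$
whose other coordinates, relative to the cubes, are $1/N$. Then $\Phi$
maps $\gamma$ injectively into the line containing $L(\gamma)$, and
agrees with $L$ on its first half. So $\Phi(\gamma)$ enters the interiors
of the images under $L$ of both cubes. These two grid cubes are therefore
retained, and $L$ restricts to a member of $\LQ(M)$ near each interior
point of $\gamma$.

Suppose that the maximal initial part of $\gamma$ on which $\Phi=L$ ends
at an interior point $z$. Near $z$, the small map $L^{-1}\Phi$ preserves
$\gamma$ and its order, and fixes a segment ending at $z$.
Proposition~\ref{it:stable}(b) and (c) show that it is the identity on
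$\gamma$ near $z$, a contradiction. Thus $\Phi=L$ on $\gamma$, and
Lemma~\ref{mi:slice} gives $\Phi_1=L_1$ on $P'$.
\end{proof}

\begin{proposition}[Isolation of the identity]\label{mi:isolation}
For each ball $B$ of $M$ there is $\varepsilon>0$ such that every
$h\in\LQ(M)$ that is defined on $B$ and satisfies
$|h-\id|\le\varepsilon$ there is the identity on a nonempty open set.
\end{proposition}

\begin{proof}
Take a cell $P=\varphi(M)\subset B$ and put
\[
 z=\varphi(2N^{-1},2N^{-2},\ldots,2N^{-n}).
\]
Each $z_i$ is a mirror value. The segment $\gamma_i$ through $z$ across
the cube, parallel to $e_i$, lies in $M$: at each level at most two of
its relative coordinates are inner. Choose $r<1/4$ so that
$B(z,r)\subset P^\circ$ is invariant under the $n$ reflections at $z$,
and restrict $h$ to this ball. Fix a star $S\subset B(z,r/4)$ at $z$ of
high level.

Fix $i$, and apply the construction above with $\Phi=h$ and
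$W=W'=\{x\in M:x_i=z_i\}$. For small $\varepsilon$, \eqref{it:onto} shows
that $g=\rho h^{-1}\rho h$ is defined on $B(z,r/3)$, and
$|g-\id|\le2\varepsilon$. By Proposition~\ref{it:stable}(a),
$B(z,r/4)\subset\Omega$, and
\[
 \Xi\cap B(z,r/4)\subset\{|x_i-z_i|\le\Theta\varepsilon\}.
\]
Fix in advance a nonempty connected open set $E$ with closure in $S^+$.
For small $\varepsilon$, it misses $\Xi$ and meets $g(E)$. By
Lemma~\ref{mi:two}, $h$ maps $S\cap W$ into $W$.

This holds for every $i$. Hence $h$ fixes $z$ and maps $\gamma_i\cap S$
into $\gamma_i$, preserving order if $\varepsilon$ is small. By
Proposition~\ref{it:stable}(a) and (c), $h$ is the identity on each
$\gamma_i$ near $z$. The point $z$ is a vertex of arbitrarily small
cells. Lemma~\ref{mi:slice} shows that $h$ is the identity on such a
cell.
\end{proof}

\section{Cell selection and translations in a thin row}

Let $f$ be as in Theorem~\ref{main:rigidity}. Fix a cell $P_0$ such that
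$f$ is quasisymmetric on a neighbourhood of $P_0$. Constants in this
section may depend on $f$. The results of Section~\ref{mi:section} will
be applied to the target $M'$, so grid homotheties now refer to the base
$N'$. The next lemma and the translation argument after it follow the
planar arguments of \cite[Sections~5 and~7]{WW26}.

\begin{lemma}[Cell selection]\label{row:selection}
There is $J$ with the following property. Among any $J+1$ subcells of
$P_0$ of one sufficiently high level, there are two distinct ones, $P$
and $\widetilde P$, such that
\[
 f\circ T=L\circ f
\]
on a nonempty open subset of $P^\circ$. Here $T$ is the translation
taking $P$ to $\widetilde P$, and $L$ is a grid homothety.
\end{lemma}

\begin{proof}
Let $P=\varphi(M)\subset P_0$ have small side $\ell$, and put
$a=\varphi(x_*)$. Then $B(a,\ell/N)\subset P^\circ$. Since $f$ is
quasisymmetric and open, $f(P^\circ)$ contains the ball of radius
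$c\diam f(P)$ about $f(a)$. Choose a cell $\psi(M')$ in this ball with
diameter comparable to $\diam f(P)$, and set
\[
 G_P=\varphi^{-1}f^{-1}\psi:M'\longrightarrow M^\circ.
\]
These maps have a common control function, and the diameters of their
images are bounded below. They and their inverses are therefore
equicontinuous.

Let $B'=B(x'_*,1/N')\subset M'$, where $x'_*=(1/N',\ldots,1/N')$. The set
$\psi(B')$ is a ball of $M'$, so $G_P$ is open on $B'$. A point of $f(P)$
outside $\psi(B')$ is at distance at least $c\diam f(P)$ from the centre
of that ball. By quasisymmetry of $f^{-1}$, the set $G_P(B')$ contains a
ball of fixed radius about $G_P(x'_*)$.

Consequently there is a fixed ball $B''\subset B'$ about $x'_*$ such
that, whenever $G_P$ and $G_{\widetilde P}$ are uniformly close, the map
$G_{\widetilde P}^{-1}G_P$ is defined on $B''$, belongs to $\LQ(M')$, and
is close to the identity. By the Arzel\`a--Ascoli theorem, for large $J$
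two of any $J+1$ maps are close enough for
Proposition~\ref{mi:isolation}. They agree on a nonempty open subset of
$B''$. This is the stated identity, with
$T=\widetilde\varphi\varphi^{-1}$ and $L=\widetilde\psi\psi^{-1}$.
\end{proof}

A \emph{row} is a finite sequence of cells of one level, each adjacent to
the next in a fixed coordinate direction. Its cubes form a box. The edges
of this box in that direction lie in $M$, and we call them the \emph{long
edges} of the row.

\begin{proposition}[Linearity on a cell]\label{row:affine}
The map $f$ is affine on $P_0$.
\end{proposition}

\begin{proof}
Consider a long edge of a row in $P_0$, of length $\ell$ and direction
$e_i$. For large $m$, the subcells of level $m$ along this edge form a
row $P_1,\ldots,P_q$. Apply Lemma~\ref{row:selection} to the first $J+1$
of them. Interchanging the two cells if necessary, we obtain a
translation $T$ by $t_me_i$, where $t_m=dN^{-m}$ and $1\le d\le J$, and a
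grid homothety $L_m$.

Let $V_m$ be the part of $M$ inside the open box of the row
$P_1,\ldots,P_{q-d}$. It is connected by Lemma~\ref{geo:slices}, and $T$
maps it onto an open subset of $M$ contained in $P_0$. So $fTf^{-1}$ is a
member of $\LQ(M')$ with connected domain $f(V_m)$. By
Proposition~\ref{mi:propagation} and continuity,
\begin{equation}\label{row:identity}
 f(x+t_me_i)=L_m(f(x)),\qquad x\in P_1\cup\cdots\cup P_{q-d}.
\end{equation}
Let $F:[0,\ell]\to M'$ be the restriction of $f$ to the edge, parametrized
by length. The ratio of $L_m$ equals
\[
 \frac{|F(\ell/2+t_m)-F(t_m)|}{|F(\ell/2)-F(0)|},
\]
which tends to $1$. It is a power of $N'$, so $L_m$ is a translation for
large $m$. Then $F$ is affine on $t_m\Z\cap[0,\ell]$. Letting
$m\to\infty$ shows that $f$ is affine on every long edge in $P_0$.

Identify $P_0$ with $M$. Let $G$ be the polynomial map, affine in each
variable separately, that agrees with $f$ at the vertices of $Q$. We
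claim that $f=G$ at each vertex $x$ of a retained cube $\varphi_d(Q)$.
Use induction on the number of coordinates of $x$ outside $\{0,1\}$. If
$d$ has an inner entry, let $i$ be its index. Otherwise take any $i$ with
$x_i\notin\{0,1\}$. In both cases $x_i\notin\{0,1\}$, and changing $d_i$
arbitrarily keeps $d$ in $D$. So $x$ lies on a long edge across $Q$ in
the direction $e_i$. The inductive hypothesis applies to its endpoints,
and $f$ and $G$ are affine on it. This proves the claim.

Repeating the argument in each subcell gives $f=G$ at the vertices of all
subcells, and hence on $P_0$. For each $i$, \eqref{row:identity} shows
that $G(x+t_me_i)-G(x)$ is constant on a cell. A separately affine
polynomial is determined by its values at the vertices of a cube. Thus
every partial derivative of $G$ is constant.
\end{proof}

\section{Recovering the parameters}

\begin{proof}[Proof of Theorem~\ref{main:rigidity}]
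By Proposition~\ref{row:affine}, $f$ agrees on $P_0$ with an affine map
$G:\R^n\to\R^{n'}$. Likewise $f^{-1}$ is affine on a cell in
$f(P_0^\circ)$. Nonempty open subsets of the compacta span their ambient
spaces. Hence $G$ is invertible and $n=n'$. Comparing topological
dimensions gives $k=k'$.

We show that $G$ permutes the coordinate directions. For $x\in M$,
consider the closed convex cone generated by $S_m(x)-x$. The convex hull
of a cell is its cube. So this cone is generated by the tangent cones at
$x$ of the retained cubes of level $m$ containing $x$. It is therefore a
product of coordinate lines and half-lines, and is independent of $m$ for
large $m$. Call it $C(x)$. For $x\in P_0^\circ$, the linear part of $G$
maps $C(x)$ onto the corresponding cone of $M'$ at $f(x)$.

Given $i$, choose $x\in P_0^\circ$ with $k$ relative coordinates other
than the $i$th equal to $2/N$, and all the others equal to $1/N$. Nearby
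points $y\in M$ have $y_i\le x_i$. So $C(x)$ has a facet normal to $e_i$,
and its image is a facet normal to a coordinate axis. Thus the matrix of
$G$ has exactly one nonzero entry in each row and column.

Since $f(P_0^\circ)$ is open in $M'$, there is an open set $O\subset\R^n$
containing $P_0^\circ$ with $G(O\cap M)=G(O)\cap M'$. Choose any $k+1$
coordinate directions, and a face $\Sigma$ parallel to them of a retained
cube in $O$. By Lemma~\ref{geo:cells}, $\Sigma\cap M$ is a copy of
$M(k+1,k,N)$. It contains $\partial\Sigma$. The components of
$\Sigma\setminus M$ are open cubes with grid vertices and with sides of
the form $(N-2)N^{-l}$.

The box $\Sigma'=G(\Sigma)$ lies in a $(k+1)$-plane $\Pi$ on which the
other coordinates are constant. Suppose that one of those constants is
inner at level $l$. Then $M'$ misses every axis-parallel line in $\Pi$
whose $k$ transverse coordinates in $\Pi$ are inner at level $l$. For
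large $l$ one such line meets $\partial\Sigma'\subset M'$. So none of the
constants is inner at any large level. Take a point of $M'$ in the
interior of $\Sigma'$, and form a small grid cube of $\Pi$ about it from
the intervals in \eqref{geo:best}. This cube lies in $\Sigma'$ and meets
$M'$ in a copy of $M(k+1,k,N')$. The holes of that copy are components of
$\Sigma'\setminus M'$.

For every large $l'$, the map $G$ therefore carries a cube of side
$(N-2)N^{-l}$, for some $l$, onto a cube of side $(N'-2)N'^{-l'}$. Since
the $k+1$ directions were arbitrary, $G$ is a similarity. Comparing two
consecutive values of $l'$ shows that $N'$ is a power of $N$. By
symmetry, $N=N'$. The ratio of $G$ is then a power of $N$. Since $G$
takes the vertices of a hole to grid points, it has the form
\eqref{main:form}.

Finally, compose $f$ with a symmetry of $Q$ so that $G$ becomes a grid
homothety. Proposition~\ref{mi:propagation} extends the identity $f=G$
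from $P_0$ to the whole domain.
\end{proof}

\section{Self-map groups and examples}\label{ex:section}

\subsection{Explicit parameters}

The compactum $M$ is Ahlfors regular of dimension $\log|D|/\log N$, where
\[
 |D|=\sum_{j=0}^k\binom nj2^{n-j}(N-2)^j.
\]
So $|D|<N^{k+1}$ implies \eqref{main:T}. Each retained cube of level one
meets one of the $2^{n-k}\binom nk$ faces of dimension $k$. Each face
meets $N^k$ cubes, and the corner cubes meet several faces. Hence
\eqref{main:T} holds for $N\ge2^{n-k}\binom nk$. For $n=k+1$ it holds for
every $N$.

\begin{example}\label{ex:parameters}
The formula for $|D|$ gives \eqref{main:T} for $M(4,2,N)$ when $N\ge22$,
and for $M(5,2,N)$ when $N\ge77$. The compacta of the second family are
all homeomorphic to $\mu^2$. Each has exactly $3840$ quasisymmetries, and
no two have quasisymmetrically equivalent nonempty open subsets. In the
same way, the compacta $M(2k+1,k,N)$ with large $N$ are pairwise
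inequivalent rigid models of $\mu^k$.
\end{example}

\subsection{The hypotheses of the distortion theorem}

\begin{example}\label{ex:spheres}
The round sphere $S^{k+1}$ is $k$-admissible and has conformal dimension
$k+1$. Linear maps in a chart are local quasisymmetries of arbitrarily
large distortion. So the strict inequality in
Theorem~\ref{main:distortion} is needed. The sphere $S^k$ has conformal
dimension $k$ and satisfies every condition except the existence of
circuits. The conclusion fails for it as well.
\end{example}

\subsection{Boundaries of hyperbolic groups}

\begin{corollary}\label{ex:groups}
Let $\Gamma$ be a hyperbolic group whose boundary $X$ is homeomorphic to
some $M(n,k,N)$, for instance to $\mu^k$ with $k\ge2$. If $\Cdim X<k+1$,
then $\QS(X)$ is uniformly quasi-M\"obius. It is a locally compact group,
and the image of $\Gamma$ is a cocompact lattice in it.
\end{corollary}

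\begin{proof}
In a visual metric, the rescaled balls of $X$ are uniformly bi-Lipschitz
to open subsets of $X$ \cite[Section~3]{BK13}. By local connectedness,
these subsets contain balls of a fixed radius about the images of the
centres. The other conditions of Definition~\ref{main:admissible} are
topological. So $X$ is $k$-admissible by Lemma~\ref{geo:admissible}.

The action of $\Gamma$ is uniformly quasi-M\"obius, and it is proper and
cocompact on distinct triples \cite{Pau96}. Choose $\delta>0$ so that
every triple can be moved to a $2\delta$-separated one. Let $\mathcal K$
be the set of $f\in\QS(X)$ that take some $\delta$-separated triple to a
$\delta$-separated triple. A ball of radius $\delta/2$ omits two points
of such a triple. By Theorem~\ref{main:distortion}, the family
$\mathcal K=\mathcal K^{-1}$ is equicontinuous.

Given $f\in\QS(X)$ and four distinct points $x_1,\ldots,x_4$, compose on
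both sides with elements of $\Gamma$ so that the first three points and
their images are $\delta$-separated. The cross-ratio
\[
 \frac{d(x_1,x_4)\,d(x_2,x_3)}{d(x_1,x_3)\,d(x_2,x_4)}
\]
is then comparable to $d(x_1,x_4)/d(x_2,x_4)$, and the same holds for the
images. Equicontinuity of $\mathcal K$ and of its inverses gives one
control function for all $f$. Hence $\mathcal K$ is compact. It is a
neighbourhood of the identity, and $\QS(X)=\Gamma\mathcal K$. Properness
on triples makes the image of $\Gamma$ discrete.
\end{proof}

The dimension hypothesis holds for convex cocompact groups whose limit
set in $S^{k+1}$ is a Sierpi\'nski space, because such limit sets are
porous. We have not verified it for any group with boundary $\mu^k$.

\section{Scope of the results}

Condition \eqref{main:T} is a real restriction. The compactum contains
the product of $[0,1]^k$ with $n-k$ Cantor sets of dimension
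$\log2/\log N$. Such a product is minimal for conformal dimension
\cite{MT10}, so
\[
 \Cdim M(n,k,N)\ge k+(n-k)\frac{\log2}{\log N}.
\]
Thus \eqref{main:T} fails for $N\le2^{n-k}$, and we do not decide
rigidity in that range. In particular, the ternary compacta of
codimension at least two, including the classical Menger sponge, are not
covered.

The condition enters the proof of Theorem~\ref{main:rigidity} only
through the bound \eqref{it:U}. For the remaining parameters in
\eqref{main:range}, rigidity is therefore reduced to that bound. The
assumption $k\ge2$ is also used in Section~\ref{mi:section}, where
identities are continued along connected mirrors. For $k=1$ these mirrors
are disconnected.

\end{document}
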